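\documentclass[a4paper,11pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bt}{\bar\tau}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\diam}{diam}

\title{Asymptotic stationarity of branching--coalescing particle systems\\
and roughness of their fronts in every dimension}
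\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Branching, jump, voter and death events generate a family of particle systems on $\Z^d$ which contains the contact process, the biased voter model and the reaction $A+A\leftrightarrow A$. The last two are standard microscopic versions of the Fisher--KPP equation.

We prove that, in every dimension and for all values of the rates, the local distribution of such a system stops evolving as time goes to infinity, uniformly over all initial states. Consequently, every evolution defined for all real times is stationary, and there are no travelling waves. We deduce that the front of $A+A\leftrightarrow A$ has diverging width in every dimension and for every branching rate. This disproves the mean-field behaviour predicted by Riordan, Doering and ben-Avraham in dimensions $d\geq4$, and rules out the flat phase suggested by simulations of Moro. The proof uses the dual process to show that a suitable conditional connection probability is almost log-convex in time, while it can only grow subexponentially.
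\end{abstract}

\noindent\textbf{\textit{Running headline:}} Asymptotic stationarity and rough fronts

\tableofcontents

\section{Introduction}\label{sec:intro}

This paper is about the long-time behaviour of a spreading population, seen by an observer who may stand anywhere, and in particular at the front. In the Fisher--KPP equation, such an observer sees a wave of fixed shape go by. We ask whether this can also happen in the particle systems that the equation is meant to approximate.

The question has two origins. The first is a theorem on one-dimensional particle systems, which says that all their limiting distributions are invariant, and which fails in general in higher dimensions. The second is a prediction from statistical physics, according to which particle fronts become sharp when the dimension is high enough. We extend the theorem to all dimensions for a family of additive systems, and we use this extension to show that the prediction is false.

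\subsection{A family of additive growth processes}\label{subsec:models}

Let $d\geq1$, and let $\mathcal N$ be a finite subset of $\Z^d\setminus\{0\}$ containing the vectors $\pm e_1,\dots,\pm e_d$. The state of the process is the set $\eta_t\subset\Z^d$ of occupied sites. For all $x\in\Z^d$ and $z\in\mathcal N$, the following events occur independently.
\begin{itemize}
\item \emph{Branching}, at rate $b(z)>0$: if $x$ is occupied, then $x+z$ becomes occupied.
\item \emph{Jump}, at rate $a(z)\geq0$: if $x$ is occupied, then $x+z$ becomes occupied and $x$ becomes empty.
\item \emph{Voter event}, at rate $v(z)\geq0$: the site $x+z$ adopts the state of $x$.
\end{itemize}
In addition, each site is emptied by a \emph{death} at rate $\delta\geq0$. No symmetry of the rates is assumed. We write $\eta^B_t$ for the process started from $B\subset\Z^d$.

Three examples are classical. In each of them, $\mathcal N=\{\pm e_1,\dots,\pm e_d\}$ and the rates do not depend on $z$.
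\begin{itemize}
\item The \emph{contact process} has $a=v=0$ and $\delta=1$.
\item The \emph{biased voter model}, or Williams--Bjerknes model, has $a=\delta=0$ and $v>0$.
\item The \emph{reaction $A+A\leftrightarrow A$}, or branching--coalescing random walk, has $v=\delta=0$ and $a>0$. It is reversible for the product measure of density $b/(a+b)$.
\end{itemize}

\subsection{Limiting distributions and Fisher waves}\label{subsec:earlier}

Mountford \cite{Mountford} and Ram\'irez and Varadhan \cite{RV} proved that, for a particle system on $\Z$ with bounded rates of finite range, every weak limit point of the law at time $t$ is invariant. Their arguments compare the process with a slightly accelerated copy of itself, which is only affordable in dimension one. Jahnel and K\"oppl \cite{JKo} obtained the same conclusion in dimension two for non-degenerate reversible systems. In dimension three, Jahnel and K\"ulske \cite{JKu} constructed systems with rapidly decaying interactions whose law is periodic in time.

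For the three examples above and a \emph{fixed} initial state, the limiting law is identified by complete convergence theorems \cite{BezG,BraG}. These theorems say nothing about the front. Indeed, following the front amounts to letting the initial state depend on $t$.

The front of $A+A\leftrightarrow A$ was computed exactly in dimension one by Doering, Burschka and Horsthemke \cite{DBH}, and its width grows like $t^{1/2}$. Riordan, Doering and ben-Avraham \cite{RDB} simulated the process started from a half-space in higher dimensions. They concluded that for $d\geq4$ the front keeps a bounded width, as in the Fisher--KPP equation. Moro \cite{Moro} then argued that the interface follows Kardar--Parisi--Zhang (KPZ) scaling. In dimension four, his data suggested a flat interface for a small branching rate and a rough one for a larger rate. This would match the weak coupling phase of the KPZ equation, and he left the existence of such a transition open.

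Rigorous lower bounds on the fluctuations of random growth were obtained for planar first-passage percolation by Pemantle and Peres \cite{PP} and by Newman and Piza \cite{NP}; see also Bates and Chatterjee \cite{BC}. These proofs use planarity, and they use the fact that a passage time is a minimum of sums of fixed weights. The second ingredient is lost as soon as occupied sites can be emptied, since a path that runs ahead then meets a different environment. We are not aware of a published proof that the front of $A+A\leftrightarrow A$ broadens in any dimension $d\geq2$.

\subsection{Asymptotic stationarity and roughness of the front}\label{subsec:results}

A function of $\eta\subset\Z^d$ is \emph{local} if it depends on finitely many sites. Our main result applies to every process of Section~\ref{subsec:models}.

\begin{thm}\label{thm:main}
For every $d\geq1$, every local function $F$ and every $\tau>0$,
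\[
\lim_{t\to\infty}\ \sup_{B\subset\Z^d}\ \big|\EE F(\eta^B_{t+\tau})-\EE F(\eta^B_t)\big|=0.
\]
\end{thm}

Let $(P_t)_{t\geq0}$ be the semigroup of the process. An \emph{entire solution} is a family of probability measures $(\mu_t)_{t\in\R}$ such that $\mu_{t+s}=\mu_tP_s$ for all $t\in\R$ and $s\geq0$. Time-periodic laws and travelling waves are examples.

\begin{cor}\label{cor:entire}
\begin{itemize}
\item[(i)] If $t_n\to\infty$ and $B_n\subset\Z^d$ are arbitrary, every weak limit point of the laws of $\eta^{B_n}_{t_n}$ is invariant.
\item[(ii)] Every entire solution is constant in time.
\end{itemize}
\end{cor}

We now turn to the front. Its height on the first axis is $h_t^B:=\sup\{n\in\Z: ne_1\in\eta^B_t\}$.

\begin{thm}\label{thm:front}
Let $d\geq1$. For the reaction $A+A\leftrightarrow A$ and the biased voter model with any rates, and for the supercritical contact process, we have
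\[
\sup_{B\subset\Z^d}\ \sup_{|x-y|=1}\big|\PP(x\in\eta_t^B)-\PP(y\in\eta_t^B)\big|\to0
\qquad\text{and}\qquad
\sup_{B\subset\Z^d}\ \sup_{n\in\Z}\PP(h^B_t=n)\to0
\]
as $t\to\infty$.
\end{thm}

Since the convergence is uniform in $B$, it also holds for random initial states. In particular, it holds for $A+A\leftrightarrow A$ started at equilibrium in a half-space, as in \cite{RDB,Moro}. The density profile then goes from $b/(a+b)$ to $0$ by steps which are uniformly small, so that its width tends to infinity. Moreover, the height of the interface is not tight under any centring. Thus there is no upper critical dimension and no flat phase. Our proof gives no rate of convergence, and so it says nothing about the values of the KPZ exponents.

The proof of Theorem~\ref{thm:main} is carried out on the dual process. We open a time window of large fixed length in its graphical construction, condition on what lies outside, and study the probability of a connection as a function of the length of the window. This function is almost log-convex, so if it varies at all, it must grow exponentially in one direction. But it can only grow subexponentially, because a small change in the speed of a path costs very little.

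The general scheme recalls Kesten's ratio limit theorem for self-avoiding walks \cite{Kesten}. The bound on the cost of a change of speed rests on counting attempts in time as well as in space, an idea that Junk \cite{Junk} used for directed polymers. Lemma~\ref{lem:junction} is a local modification argument in the tradition of \cite{Kesten,BK}.

In Section~\ref{sec:dual}, we construct the process and its dual, and restate Theorem~\ref{thm:main} in dual terms. Section~\ref{sec:speed} deals with the cost of a change of speed. Section~\ref{sec:cube} contains the growth bound and the convexity estimate for connections inside one cube. They are combined in Section~\ref{sec:window} to prove Theorem~\ref{thm:main}. Corollary~\ref{cor:entire} and Theorem~\ref{thm:front} are proved in Section~\ref{sec:front}.

\section{Graphical construction and dual process}\label{sec:dual}

Throughout, $|\cdot|$ is the supremum norm, which is also used for distances and diameters, and $\varrho:=\max_{z\in\mathcal N}|z|$.

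\subsection{Open paths}

We use the construction of Harris \cite{Harris}. The events of Section~\ref{subsec:models} are the points of independent Poisson processes, and we call them \emph{marks}. Branching, jump and voter marks carry an arrow from $x$ to $x+z$, and they \emph{touch} both ends of this arrow. A death mark touches its own site. A jump mark \emph{blocks} the tail of its arrow, a voter mark blocks the head, and a death mark blocks its site. Let $r$ be the total rate of the marks touching a given site.

A \emph{route} is a right-continuous, piecewise constant path $\gamma$ in $\Z^d$ which changes position only by following an arrow at the time of the corresponding mark. Its \emph{move} at time $s$ is the pair $(\gamma(s-),\gamma(s))$. A route is an \emph{open path} if it never makes the move $(x,x)$ at the time of a mark blocking $x$. Then $\eta_t^B$ is the set of endpoints at time $t$ of the open paths starting from $B$ at time $0$.

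Assign each mark to the site that it blocks, or to its tail if it is a branching mark. The open paths confined to a space-time region only depend on the marks assigned to that region. Hence:
\begin{equation}\label{eq:indep}
\text{the families of open paths confined to disjoint regions are independent.}
\end{equation}
We shall also use the fact that an open path can stay put for a time $h$ with probability at least $e^{-rh}$.

\subsection{A dual version of Theorem~\ref{thm:main}}

Reversing time and all arrows exchanges jump marks with voter marks, and maps open paths to open paths. This defines a dual process $(\xi_t)_{t\geq0}$, which belongs to the same family and satisfies
\begin{equation}\label{eq:duality}
\PP(\eta^B_t\cap A\neq\emptyset)=\PP(\xi^A_t\cap B\neq\emptyset)=:U_t(A,B).
\end{equation}
Every local function is a linear combination of a constant and of functions $\one\{\eta\cap A\neq\emptyset\}$ with $A$ finite. Therefore, Theorem~\ref{thm:main} follows from the next proposition, applied with $\tau_0=\tau$ and $\tau_0=-\tau$.

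\begin{prop}\label{prop:dual}
For every finite $A\subset\Z^d$ and every $\tau_0\in\R$,
\[
\limsup_{t\to\infty}\ \sup_{B\subset\Z^d}\big(U_{t+\tau_0}(A,B)-U_t(A,B)\big)\leq0.
\]
\end{prop}

Until the end of Section~\ref{sec:window}, all marks, rates and paths are those of the dual process. We write $\xi_t=\xi_t^{\{0\}}$ and $G(t,x):=\PP(x\in\xi_t)$.

\subsection{Estimates on paths}

For a route $\gamma$, a time interval $J$ and an integer $R\geq0$, let $N_R(\gamma,J)$ be the number of marks with times $s\in J$ which touch a site within distance $R$ of $\gamma(s-)$. In particular, $\gamma$ jumps at most $N_0(\gamma,J)$ times during $J$.

\begin{lem}\label{lem:routes}
Let $J$ have length $h$, and let $r_R:=(2R+1)^dr$. The probability that some route with a given position at the start of $J$ satisfies $N_R(\gamma,J)\geq n$ is at most $(2r_Rh)^n/n!\leq(2er_Rh/n)^n$.
\end{lem}

\begin{proof}
List the first $n$ marks which are counted, and record whether the route follows each of them. By the Mecke formula \cite[Chapter~4]{LP}, the expected number of possible lists is at most $(2r_Rh)^n/n!$.
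\end{proof}

As a consequence, for every $K>0$ there exists $C_K$ such that
\begin{equation}\label{eq:far}
G(t,x)\leq e^{-K|x|}\qquad\text{whenever }|x|\geq C_Kt.
\end{equation}
The next lemma is a standard consequence of subadditivity. Its proof is given in Appendix~\ref{app:rate}.

\begin{lem}\label{lem:rate}
There exists a convex function $I:\R^d\to[0,\infty)$ with compact sublevel sets such that $G(t,x)\leq e^{-tI(x/t)}$ for all $t>0$ and $x\in\Z^d$. Moreover, for every $K>0$,
\[
\lim_{t\to\infty}\ \sup_{|x|\leq Kt}\big|t^{-1}\log G(t,x)+I(x/t)\big|=0.
\]
\end{lem}

We think of $I(z/\ell)$ as the cost per unit time of a displacement $z$ in time $\ell$. Open paths rarely have a large total cost.

\begin{lem}\label{lem:cost}
There exists $C_0\geq1$ such that, for all $\ell\geq1$ and $n\geq1$,
\[
\EE\bigg[\max_\gamma\ \exp\bigg(\frac\ell2\sum_{j=1}^nI\Big(\frac{\gamma(j\ell)-\gamma((j-1)\ell)}{\ell}\Big)\bigg)\bigg]\leq(C_0\ell^d)^n.
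\]
Here $\gamma$ ranges over the open paths of duration $n\ell$ from a given site, and $\max\emptyset=0$.
\end{lem}

\begin{proof}
Bound the maximum by the sum over $\gamma(\ell),\dots,\gamma(n\ell)$. This gives the $n$-th power of $\sum_zG(\ell,z)e^{\ell I(z/\ell)/2}$. By Lemma~\ref{lem:rate}, this sum is at most $\sum_zG(\ell,z)^{1/2}$, which is $O(\ell^d)$ by \eqref{eq:far}.
\end{proof}

\section{The cost of a change of speed}\label{sec:speed}

The purpose of this section is to show that a displacement of low cost can be performed slightly faster or slightly slower, at a price which is subexponential in the time gained or lost.

\begin{prop}\label{prop:retime}
Let $\beta>0$ and $\tau_1\geq1$. There exist $\bt\geq\tau_1$, $T\geq2\bt$, $\kappa\in(0,1)$ and $D<\infty$ such that the following holds for both values $T'=T\pm\bt$.
\begin{itemize}
\item[(i)] We have $C_0T'^{\,d}\leq e^{\kappa T'/8}$.
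\item[(ii)] If $z\in\Z^d$ and $I(z/T')\leq\kappa$, then with probability at least $e^{-\beta\bt}$ there is an open path from $(0,0)$ to $(z,T)$ which stays within distance $D$ of $0$.
\end{itemize}
\end{prop}

We prove it at the end of the section. The main step is the following property of $I$, which is false for branching random walks without coalescence.

\begin{lem}\label{lem:flat}
If $I(w)=0$, then the only subgradient of $I$ at $w$ is $0$.
\end{lem}

\begin{proof}
Suppose that $\theta\neq0$ is a subgradient at $w$. Define the \emph{height} of a space-time point by $h(x,s):=\theta\cdot(x-sw)$. By Lemma~\ref{lem:rate}, $G(s,x)\leq e^{-h(x,s)}$. For $y>0$, let $\pi(y)>0$ be the probability that an open path from $(0,0)$ reaches a height at least $y$.

Assume that $\pi(y_0)>e^{-\lambda y_0}$ for some $\lambda,y_0>0$. By monotone convergence, this inequality remains true for paths confined to a large enough box $[-L_0,L_0]^d\times[0,L_0]$. The strong Markov property then gives, for all $n\geq1$,
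\begin{equation}\label{eq:concat}
\PP\big(\text{an open path from $(0,0)$ in $[-nL_0,nL_0]^d\times[0,nL_0]$ reaches height }ny_0\big)\geq e^{-\lambda ny_0}.
\end{equation}

\emph{Step 1: normalisation.} Let the path in \eqref{eq:concat} stay put until the next integer time, and sum the bound $G\leq e^{-h}$ over the possible endpoints. This shows that the left-hand side of \eqref{eq:concat} is $O(n^{d+1}e^{-ny_0})$, and hence that $\lambda\geq1$. Thus $\inf_{y>0}(-y^{-1}\log\pi(y))$ belongs to $[1,\infty)$. Multiplying $h$ by a positive constant, we may assume that this infimum is equal to $1$. From now on,
\begin{equation}\label{eq:pi}
\pi(y)\leq e^{-y}\qquad\text{for all }y>0,
\end{equation}
we still have $G\leq e^{-h}$, and for every $\lambda>1$ there exist $y_0$ and $L_0$ for which \eqref{eq:concat} holds. We shall contradict \eqref{eq:pi}.

\emph{Step 2: many points are reached at logarithmic heights.} Let $\zeta:=1/(4(d+1))$, $\lambda':=1/(1+\zeta)$ and
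\[
Z_s:=\sum_xG(s,x)e^{\lambda'h(x,s)}.
\]
A union bound gives $Z_{ns}\leq Z_s^n$. Since $I(w)=0$, the term with $x$ closest to $nsw$ shows that $Z_{ns}\geq e^{-o(n)}$. Hence $Z_s\geq1$ for all $s$.

Let $t$ be a large integer, and set
\[
h_-:=\frac{(d+1)\log t}{\lambda'},\qquad h_+:=\frac{(d+1)\log t}{1-\lambda'}.
\]
By \eqref{eq:far}, there exists $C$ such that the sites with $|x|>Ct$ contribute $o(1)$ to $Z_s$, uniformly in $s\in[t,2t]$. Each remaining site with $h(x,s)\notin[-h_-,h_+]$ contributes at most $t^{-d-1}$, because $G\leq\min(1,e^{-h})$.

Let $\cS$ be the set of $(x,s)$ such that $s\in[t,2t]$ is an integer, $|x|\leq Ct$ and $h(x,s)\in[-h_-,h_+]$. On $\cS$ we have $e^h\geq t^{-1/4}e^{\lambda'h}$. Summing over $s$, we obtain
\begin{equation}\label{eq:many}
\sum_{(x,s)\in\cS}G(s,x)e^{h(x,s)}\geq\tfrac12\,t^{3/4}.
\end{equation}

\emph{Step 3: each of these points makes its own attempt.} Let $Y:=h_++(d+2)\log t$. There exists $K=K(d)$ such that $Y-h\leq K\log t$ on $\cS$. Apply \eqref{eq:concat} with $\lambda=1+1/(4K)$ and $n=\lceil(Y-h(x,s))/y_0\rceil$. For each $(x,s)\in\cS$, we obtain an event $F_{x,s}$ on which an open path from $(x,s)$ reaches height $Y$ inside a space-time box of side $O(\log t)$ starting at time $s$. For some constant $c>0$, it satisfies
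\[
c\,t^{-1/4}e^{h(x,s)-Y}\leq\PP(F_{x,s})\leq t^{-d-2},
\]
where the upper bound comes from \eqref{eq:pi}.

Split $\cS$ into $O((\log t)^{d+1})$ classes, in each of which the boxes are disjoint. Let $\cS'$ be the class with the largest contribution to \eqref{eq:many}, and let $F'_{x,s}:=\{x\in\xi_s\}\cap F_{x,s}$. If $(x,s)\neq(x',s')$ belong to $\cS'$ and $s\leq s'$, then $F_{x',s'}$ is independent of $F'_{x,s}$ by \eqref{eq:indep}. Since $|\cS|=O(t^{d+1})$, Bonferroni's inequality yields
\[
\pi(Y)\geq\big(1-O(1/t)\big)\sum_{(x,s)\in\cS'}\PP(F'_{x,s})\geq c'\,t^{1/2}(\log t)^{-d-1}e^{-Y}.
\]
For $t$ large, this contradicts \eqref{eq:pi}.
\end{proof}

\begin{proof}(Proposition~\ref{prop:retime})
Let $\mathcal Z:=\{I=0\}$, which is compact and possibly empty. As $\epsilon\to0$, we have $I((1\pm\epsilon)w)=o(\epsilon)$ uniformly in $w\in\mathcal Z$. Otherwise, convexity would give points tending to a point of $\mathcal Z$, with subgradients bounded away from $0$ and from infinity. A limit of these subgradients would contradict Lemma~\ref{lem:flat}.

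Choose $\epsilon\in(0,1/2)$ such that $I((1\pm\epsilon)w)\leq\beta\epsilon/4$ on $\mathcal Z$. By compactness, there exists $\kappa\in(0,1)$ such that $I((1\pm\epsilon)w)\leq\beta\epsilon/2$ whenever $I(w)\leq\kappa$. Take $\bt:=\epsilon T$, so that $z/T=(1\pm\epsilon)z/T'$. For $T$ large, we have $\bt\geq\tau_1$ and (i) holds. Moreover, Lemma~\ref{lem:rate} gives $G(T,z)\geq2e^{-\beta\bt}$ for all $z$ as in (ii). Finally, by Lemma~\ref{lem:routes} we can choose $D$ so that confinement removes a probability at most $e^{-\beta\bt}$.
\end{proof}

\section{Crossing probabilities of a cube}\label{sec:cube}

In this section, $k$ is a large integer, $Q\subset\Z^d$ is a cube with $k^2$ sites per side, and $X,Y$ are subsets of $\Z^d$. A \emph{crossing} of duration $\ell$ is an open path on $[0,\ell]$ which stays in $Q$, starts in $X$ and ends in $Y$. Let $q(\ell)$ be the probability that a crossing exists. It is a smooth function of $\ell$, and
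\begin{equation}\label{eq:stay}
q(\ell+h)\geq e^{-rh}q(\ell)\qquad\text{for all }h\geq0.
\end{equation}
The \emph{contact set} $C_\sigma$ is the set of the positions of all crossings at time $\sigma$. We set $\diam\emptyset=0$.

We prove two estimates, both uniform in $X$ and $Y$. The first one limits the growth of $q$.

\begin{prop}\label{prop:growth}
Let $\beta,\bt,T,\kappa,D$ be as in Proposition~\ref{prop:retime}. Define $\tilde q$ like $q$, with $Q$ replaced by the set of sites within distance $D$ of $Q$. For $k$ large enough and $\ell=k\pm\bt$, if $q(\ell)\geq e^{-\kappa k/10}$, then $q(\ell)\leq4e^{\beta\bt}\,\tilde q(k)$.
\end{prop}

The second one says that $q$ is almost log-convex, unless the contact sets are wide.

\begin{prop}\label{prop:convex}
For every $\alpha>0$, there exists $C_1$ with the following property. For every integer $R\geq1$ and every $k\geq k_0(\alpha,R)$, there is an integer $n=n(\alpha,R,k)$ such that, if $\ell\in[k/2,2k]$ and $q(\ell)\geq e^{-k}$, then for all $\beta\in\R$,
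\[
q''-2\beta q'+\beta^2q\geq-(\alpha q+C_1W)\qquad\text{and}\qquad(q')^2\leq\alpha q+C_1W.
\]
Here all functions are evaluated at $\ell$, and
\[
W(\ell):=\frac1n\sum_{i=0}^{n-1}\PP\big(\diam C_{i\ell/n}>R\big).
\]
\end{prop}

It is important that $C_1$ does not depend on $R$. The proof of Proposition~\ref{prop:convex} occupies Sections~\ref{subsec:deriv} to~\ref{subsec:junction}.

\subsection{Replacing a piece of a crossing}

\begin{proof}(Proposition~\ref{prop:growth})
Let $T':=T\pm\bt$, with the same sign as in $\ell$. Consider the first $m:=\lfloor\ell/T'\rfloor$ consecutive time intervals of length $T'$. Call a displacement $z$ \emph{cheap} if $I(z/T')\leq\kappa$.

By Lemma~\ref{lem:cost}, Markov's inequality and Proposition~\ref{prop:retime}(i), the probability that some open path from $Q$ has a displacement which is not cheap in at least half of these intervals is at most
\[
k^{2d}e^{-\kappa mT'/4}e^{\kappa mT'/8}.
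\]
For $k$ large, this is at most $q(\ell)/2$. Hence there is a deterministic interval $J$ among the $m$ such that, with probability at least $q(\ell)/4$, some crossing has a cheap displacement during $J$.

On this event, there exist $x,x'\in Q$ such that $x'-x$ is cheap, $X$ is joined to $x$ before $J$, and $x'$ is joined to $Y$ after $J$. The existence of such a pair only depends on the marks outside $J$, and we select one using these marks. Now replace $J$ by an independent interval of length $T$, so that the total duration becomes $k$. By Proposition~\ref{prop:retime}(ii), $x$ is joined to $x'$ in this interval, within distance $D$ of $Q$, with probability at least $e^{-\beta\bt}$.
\end{proof}

\subsection{Derivatives of the crossing probability}\label{subsec:deriv}

Let $\omega$ be the Poisson process of the marks touching $Q$ during $(0,\ell)$, and let $\mu$ be its intensity. Let $f(\omega)$ be the indicator that a crossing exists. On $\{f=1\}$, set
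\[
S_+:=\#\{e\in\omega:f(\omega-e)=0\},\qquad S_-:=\mu\{e:f(\omega+e)=0\}.
\]
For two additional marks $e,e'$, let $f_{ij}:=f(\omega+ie+je')$, where $i,j\in\{0,1\}$. We say that $e$ and $e'$ are \emph{parallel} if one corner of the square array $(f_{ij})$ is $0$ while its two neighbours are $1$. Let
\[
\Delta:=\iint\PP(e\text{ and }e'\text{ are parallel})\,\mu(de)\mu(de').
\]

\begin{lem}\label{lem:deriv}
For all $\beta\in\R$,
\[
\ell^2(q''-2\beta q'+\beta^2q)\geq-\Delta-\EE[fS_+]\qquad\text{and}\qquad\ell^2(q')^2\leq2\Delta+\EE[fS_-].
\]
\end{lem}

\begin{proof}
Multiplying the duration by a constant is equivalent to multiplying $\mu$ by that constant. Russo's formula for Poisson processes \cite[Chapter~19]{LP} therefore gives
\[
\ell q'=\int\EE[f(\omega+e)-f(\omega)]\,\mu(de),\qquad
\ell^2q''=\iint\EE[f_{11}+f_{00}-f_{10}-f_{01}]\,\mu(de)\mu(de').
\]
Let $S:=S_+-S_-$. By the Mecke formula, $\ell q'=\EE[fS]$ and $\EE[f(S^2-S_+)]=\iint\EE[\Psi]\,d\mu\,d\mu$, where
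\[
\Psi:=(f_{11}+f_{00})(1-f_{10})(1-f_{01})-(f_{10}+f_{01})(1-f_{00})(1-f_{11}).
\]
By inspection, $\Psi=f_{11}+f_{00}-f_{10}-f_{01}$ unless exactly three corners are equal to $1$. In that case, the two sides differ by $1$ and the marks are parallel. Hence
\[
\ell^2(q''-2\beta q'+\beta^2q)\geq\EE[f(S-\beta\ell)^2]-\EE[fS_+]-\Delta,
\]
which gives the first inequality.

For the second one, define $S_\pm^c$ in the same way from $1-f$. Then $\ell q'=\EE[(1-f)(S^c_--S_+^c)]$, and so
\[
\ell^2(q')^2\leq\EE\big[(1-f)(S^c_++S^c_-)^2\big].
\]
By the Mecke formula, the right-hand side is the sum of $\EE[(1-f)S_+^c]=\EE[fS_-]$ and of the integrated expected number of corners equal to $0$ with both neighbours equal to $1$. There are at most two such corners.
\end{proof}

\subsection{Parallel marks and junctions}\label{subsec:parallel}

Fix $\alpha_1\in(0,1)$. We choose three integers $K$, $M$ and $K'$, where $K$ only depends on the model, $M\geq1/\alpha_1$ also depends on $\alpha_1$, and $K'$ also depends on $R$. Divide $[0,\ell]$ into $M$ equal \emph{blocks}, and each block into $4K'k$ equal \emph{slots}. There are $n:=4K'kM$ slots, with endpoints $\sigma_i:=i\ell/n$. Their length is at least $1/(8K'M)$.

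Let $\cT$ be the event that every route $\gamma$ contained in $Q$ satisfies
\[
N_0(\gamma,[0,\ell])\leq Kk,\qquad N_0(\gamma,J)\leq\alpha_1k\ \text{ for each block }J,\qquad N_R(\gamma,[0,\ell])\leq K'k.
\]
Let $N$ be the maximum of $N_0(\gamma,[0,\ell])$ over these routes. By Lemma~\ref{lem:routes} and a union bound over the $k^{2d}$ starting sites, we can choose the three integers so that, for $k$ large,
\begin{equation}\label{eq:tame}
\PP(\cT^c)\leq3e^{-2k}\qquad\text{and}\qquad\EE\big[(2k+N)^2\one_{\cT^c}\big]=O(k^2e^{-2k}).
\end{equation}

On $\{f=1\}$, call a slot $[\sigma_i,\sigma_{i+1}]$ a \emph{junction} if every site of $C_{\sigma_i}$ is joined to every site of $C_{\sigma_{i+1}}$ by an open path in $Q$ during this slot. Let $\cJ$ be the event that every block contains a junction.

\begin{lem}\label{lem:parallel}
There exists $C_2$, depending only on the model, such that for $k$ large,
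\[
k^{-2}\Delta\leq C_2\Big(\alpha_1q+\PP\big(\{f=1\}\cap\cT\cap\cJ^c\big)+e^{-2k}\Big).
\]
\end{lem}

\begin{proof}
If $e$ carries an arrow, let $\bar e$ be the branching mark with the same time and the same arrow. If $e$ is a death mark, let $\bar e$ be void. The open paths of $\omega$, and those of $\omega+e$, are obtained from the open paths of $\omega+\bar e$ by forbidding at most one move at the time of $e$. This move starts from a site touched by $e$.

Suppose that $e$ and $e'$ are parallel, and consider the moves forbidden in a corner which is $0$ and has both neighbours equal to $1$. There must be two of them, say $\mathsf a$ and $\mathsf a'$, and in $\omega+\bar e+\bar e'$,
\begin{equation}\label{eq:critical}
\text{every crossing makes $\mathsf a$ or $\mathsf a'$, some crossing avoids $\mathsf a$, and some crossing avoids $\mathsf a'$.}
\end{equation}

A \emph{token} is either a branching mark of $\omega$, or a point of $Q\times(0,\ell)$, which touches its own site. Let $\mathfrak m$ be counting measure on the tokens of the first kind plus Lebesgue measure on those of the second kind. A pair of tokens with different times is \emph{critical} if \eqref{eq:critical} holds in $\omega$ for two moves made at these times, from sites touched by the respective tokens. Since $b(z)>0$ for all $z\in\mathcal N$, the Mecke formula gives
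\[
\Delta\leq C\,\EE\big[\mathfrak m\otimes\mathfrak m(\text{critical pairs})\big],
\]
where $C$ only depends on the rates. Note that the tokens touching a route $\gamma$ during an interval $J$ have mass at most $|J|+N_0(\gamma,J)$.

There are no critical pairs if $f=0$. Otherwise, fix a crossing $\gamma_0$. In a critical pair, $\gamma_0$ makes one of the two moves. At the price of a factor $2$, assume that it makes $\mathsf a$, at time $s$. Then the first token touches $\gamma_0$, and $\mathsf a$ is determined by $s$. Choose a crossing $\gamma_s$ which avoids $\mathsf a$, in a way that depends only on $s$ and $\omega$. It makes $\mathsf a'$, so the second token touches $\gamma_s$. Hence the critical pairs have mass at most $2(2k+N)^2$.

Moreover, no junction lies strictly between the times of $\mathsf a$ and $\mathsf a'$. Indeed, we could follow a crossing which avoids the earlier move, pass through the junction, and continue along a crossing which avoids the later move. On $\cJ$, the second token therefore lies in the block of $s$ or in an adjacent block. On $\cT\cap\cJ$, the mass is thus at most
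\[
2(2+K)k\cdot3(2k/M+\alpha_1k)\leq18(2+K)\alpha_1k^2.
\]
On $\cT\cap\cJ^c$, it is at most $2(2+K)^2k^2$. On $\cT^c$, we use \eqref{eq:tame}.
\end{proof}

\subsection{Narrow contact sets produce junctions}\label{subsec:junction}

\begin{lem}\label{lem:junction}
There exists $C_3=C_3(\alpha_1,R)$ such that $\PP\big(\{f=1\}\cap\cT\cap\cJ^c\big)\leq2MW+C_3q/k$.
\end{lem}

\begin{proof}
Call the slot $[\sigma_i,\sigma_{i+1}]$ \emph{wide} if $\diam C_{\sigma_i}>R$. By Markov's inequality, the probability that at least half of the slots of some block are wide is at most $2MW$. Fix a block. Let $E$ be the event that $f=1$, that $\cT$ holds, that this block contains no junction, and that fewer than half of its slots are wide. It suffices to prove that $\PP(E)=O(q/k)$.

For $x\in Q$, let $P_x$ be the box of the sites of $Q$ within distance $R$ of $x$. For a slot $i$ of the block, let $E_{i,x}$ be the event that
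\begin{itemize}
\item $f=1$ and the block contains no junction;
\item $C_{\sigma_i}\subset P_x$;
\item no mark touches $P_x$ during slot $i$.
\end{itemize}
On $E$, fix a crossing $\gamma_0$. At least $2K'k$ slots of the block are not wide. If some mark touches $P_{\gamma_0(\sigma_i)}$ during slot $i$, then the first such mark is counted in $N_R(\gamma_0,[0,\ell])$. This happens for at most $K'k$ slots. Therefore,
\begin{equation}\label{eq:manyslots}
K'k\,\PP(E)\leq\sum_{i,x}\PP(E_{i,x}).
\end{equation}

For each $x$, fix a nearest-neighbour walk in $P_x$, of length $O(R^d)$, which visits all of $P_x$ and then visits all of $P_x$ again. Let $E'_{i,x}$ be the set of configurations obtained from one in $E_{i,x}$ by adding branching marks along the steps of this walk, in order, at any times in slot $i$. The length of a slot is bounded below, so
\[
\PP(E'_{i,x})\geq c\,\PP(E_{i,x})
\]
for some $c=c(\alpha_1,R)>0$.

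Consider a configuration in $E'_{i,x}$. No arrow enters or leaves $P_x$ during slot $i$. A crossing which is outside $P_x$ during this slot uses no added mark, so it would be a crossing of the original configuration with $\gamma(\sigma_i)\notin P_x$. This is impossible. Thus all crossings are in $P_x$ during slot $i$, and the added marks make this slot a junction.

On the other hand, adding branching marks can only enlarge the contact sets, and the marks in the other slots are unchanged. Hence the other slots of the block are still not junctions. It follows that the configuration determines $i$, and that $x$ lies within distance $R$ of any given point of $C_{\sigma_i}$. We conclude that
\[
\sum_{i,x}\one_{E'_{i,x}}\leq(2R+1)^df.
\]
Together with \eqref{eq:manyslots}, this gives $\PP(E)\leq(2R+1)^dq/(cK'k)$.
\end{proof}

\begin{proof}(Proposition~\ref{prop:convex})
A mark whose removal or addition destroys all crossings must touch any given crossing. Hence $S_+\leq N$ and $S_-\leq r\ell$. Since $q\geq e^{-k}$, \eqref{eq:tame} shows that $\EE[f(S_++S_-)]=O(k)\,q$. By Lemmas~\ref{lem:parallel} and~\ref{lem:junction},
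\[
k^{-2}\Delta\leq C_2\big(\alpha_1+C_3/k+e^{-k}\big)q+2C_2MW.
\]
We insert these bounds in Lemma~\ref{lem:deriv} and use $\ell\geq k/2$. The result follows with $\alpha_1:=\min(1/2,\alpha/(16C_2))$ and $C_1:=16C_2M$, once $k$ is large enough.
\end{proof}

\section{Asymptotic stationarity of connection probabilities}\label{sec:window}

We now prove Proposition~\ref{prop:dual}. Fix a finite set $A$, a real number $\tau_0\neq0$ and $\varepsilon\in(0,1/2)$, and let $L:=\log(1/\varepsilon)$. Choose $\beta>0$ and $\tau_1\geq\max(1,|\tau_0|)$ such that
\begin{equation}\label{eq:choice}
e^{\beta|\tau_0|}\leq2,\qquad(e^{\beta|\tau_0|}-1)L\leq\varepsilon,\qquad2^{d+3}L|\tau_0|/\tau_1\leq\varepsilon.
\end{equation}
Let $\bt,T,\kappa,D$ be given by Proposition~\ref{prop:retime}. In all this section, $\tau$ ranges over $[-\bt,\bt]$, the integer $k$ is large compared with the constants just chosen, and $t\geq2k$. All estimates are uniform in $B$.

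\subsection{A time window of variable length}

Let $s$ be uniform on $[0,t-k]$. Given $s$, take two independent graphical constructions, of durations $s$ and $t-k-s$. Let $X$ be the set of sites reached from $A$ at the end of the first one. Let $Y$ be the set of sites from which $B$ is reached in the second one. Independently, partition $\Z^d$ into cubes of side $k^2$, with a uniformly random shift. Let $\cG$ be the $\sigma$-field generated by $s$, $X$, $Y$ and the partition.

Between the two constructions, we insert an independent \emph{window} of duration $k+\tau$. The result is a graphical construction of duration $t+\tau$, which is independent of $s$ and of the partition. Let $V(\tau)$ be the conditional probability, given $\cG$, that no open path joins $X$ to $Y$ across the window. Then
\begin{equation}\label{eq:UV}
U_{t+\tau}(A,B)=1-\EE[V(\tau)].
\end{equation}

For a cube $Q$ of the partition, let $q_Q(\tau)$ be the probability $q(k+\tau)$ of Section~\ref{sec:cube}, for these sets $X$ and $Y$. Call $Q$ \emph{admissible} if $q_Q(-\bt)\geq e^{-\kappa k/20}$. There are finitely many admissible cubes, because $X$ is finite. By \eqref{eq:stay}, they satisfy
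\[
q_Q(\tau)\geq e^{-\kappa k/10}\geq e^{-k}\qquad\text{for all }\tau.
\]
From now on, all sums and products over $Q$ are over admissible cubes. Set
\[
\Lambda(\tau):=\sum_Qq_Q(\tau),\qquad\widetilde V(\tau):=\prod_Q\big(1-q_Q(\tau)\big).
\]
By \eqref{eq:indep}, $\widetilde V(\tau)$ is the conditional probability that no admissible cube is crossed. In particular, $\widetilde V\geq V$. We shall work on the event $\cV:=\{V(0)\geq\varepsilon\}$.

\begin{lem}\label{lem:bounded}
On $\cV$, we have $\Lambda(0)\leq L$ and $\Lambda(\pm\bt)\leq2^{d+2}Le^{\beta\bt}$. Moreover, for all $\tau$,
\[
\Lambda(\tau)\leq\Lambda^*:=1+2^{d+2}Le^{(\beta+2r)\bt}.
\]
\end{lem}

\begin{proof}
The first bound follows from $V(0)\leq\widetilde V(0)\leq e^{-\Lambda(0)}$. Next, split the cubes into $2^d$ classes, in each of which their $D$-neighbourhoods are disjoint. By \eqref{eq:indep}, the sum of the probabilities $\tilde q(k)$ over one class is at most $-\log V(0)\leq L$. Proposition~\ref{prop:growth} then gives the second bound. The last one follows from \eqref{eq:stay}.
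\end{proof}

\subsection{Comparison between the cubes and the whole space}

We first check that little is lost by keeping only the crossings of admissible cubes.

\begin{lem}\label{lem:loss}
There exist numbers $\epsilon_k\to0$ such that $\EE[\widetilde V(\tau)-V(\tau)]\leq\epsilon_k$ for all $\tau$ and all $t\geq t_0(k)$.
\end{lem}

\begin{proof}
The expectation is the probability that $A$ is joined to $B$ while no admissible cube is crossed. On the event that $A$ is joined to $B$, choose an open path $\gamma$ realising the connection, as a function of the marks only. Let $\ell:=k+\tau$ and $z:=\gamma(s+\ell)-\gamma(s)$. Consider the following conditions.
\begin{itemize}
\item[(a)] The path $\gamma$ jumps at most $k^{3/2}$ times in the window.
\item[(b)] The distance from $\gamma(s)$ to the complement of its cube is larger than $\varrho k^{3/2}$.
\item[(c)] We have $I(z/\ell)\leq\kappa/40$.
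\end{itemize}
If they all hold, then $\gamma$ crosses the cube $Q$ containing $\gamma(s)$. Furthermore, $\gamma(s)\in X$ and $\gamma(s)+z\in Y$, so Lemmas~\ref{lem:routes} and~\ref{lem:rate} give, for $k$ large,
\[
q_Q(-\bt)\geq G(k-\bt,z)-e^{-k}\geq e^{-\kappa k/20}.
\]
Thus $Q$ is admissible. It remains to bound the probability that $\gamma$ exists and one of the conditions fails.

By Lemma~\ref{lem:routes}, the expected total number of jumps of $\gamma$ is $O(t)$. Since $s$ is uniform, the expected number of jumps in the window is $O(k)$, and (a) fails with probability $O(k^{-1/2})$. The same bound holds for (b), thanks to the random shift.

For (c), fix $s_0\in[0,\ell)$ and consider the consecutive intervals $[s_0+j\ell,s_0+(j+1)\ell]$ contained in $[0,t+\tau]$. Let $z_j$ be the displacements of $\gamma$ over these intervals. By Lemma~\ref{lem:cost} and Jensen's inequality,
\[
\EE\Big[\ell\sum_jI(z_j/\ell)\,;\ \gamma\text{ exists}\Big]\leq2\log\Big(1+\EE|\xi^A_{s_0}|\,(C_0\ell^d)^{(t+\tau)/\ell}\Big).
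\]
By \eqref{eq:far}, $\EE|\xi^A_{s_0}|$ is bounded in terms of $k$ and $A$. Integrating over $s_0$ and dividing by $\ell(t-k)$, we obtain
\[
\EE[I(z/\ell)\,;\ \gamma\text{ exists}]=O(k^{-1}\log k)\qquad\text{for }t\geq t_0(k).
\]
Markov's inequality completes the proof.
\end{proof}

Next, we control the wide contact sets. Let $C^Q_\sigma$ be the contact set of the cube $Q$, at time $\sigma$ of the window. Let $\cC^{t+\tau}_u$ be the set of the positions at time $u$ of all open paths joining $A$ to $B$ in time $t+\tau$. The law of this second set does not involve $k$.

\begin{lem}\label{lem:wide}
For all $R\geq1$, all $\tau$ and all $\sigma\in[0,k+\tau]$,
\[
V(\tau)\sum_Q\PP\big(\diam C^Q_\sigma>R\,\big|\,\cG\big)\leq4^d\,\PP\big(R<\diam\cC^{t+\tau}_{s+\sigma}\leq3k^2\,\big|\,\cG\big)+e^{-k}\Lambda(\tau).
\]
\end{lem}

\begin{proof}
We work conditionally on $\cG$. Let $O_Q$ be the event that no open path joins $X$ to $Y$ across the window while avoiding $Q$. It has probability at least $V(\tau)$, and it is independent of $C^Q_\sigma$ by \eqref{eq:indep}.

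Let $F_Q$ be the event that some route in the window visits both $Q$ and a site at distance more than $k^2$ from $Q$. If such a route starts at distance $j$ from $Q$, it jumps at least $\max(j,k^2/2)/\varrho$ times. Summing Lemma~\ref{lem:routes} over the starting sites, we obtain $\PP(F_Q)\leq e^{-2k}\leq e^{-k}q_Q(\tau)$.

On the event $\{\diam C^Q_\sigma>R\}\cap O_Q\cap F_Q^c$, the set $\cC^{t+\tau}_{s+\sigma}$ contains $C^Q_\sigma$ and lies within distance $k^2$ of $Q$. Its diameter therefore belongs to $(R,3k^2]$. Such a set meets at most $4^d$ cubes, so at most $4^d$ of these events occur at once. Summing over $Q$ gives the result.
\end{proof}

\subsection{Choice of the scale and conclusion}

\begin{proof}(Proposition~\ref{prop:dual})
Set
\[
c:=\tfrac12e^{-2\Lambda^*/\varepsilon}<\varepsilon,\qquad\chi:=\frac{\varepsilon^2}{8\bt},\qquad\alpha:=\frac{\varepsilon\chi}{4\bt\Lambda^*}.
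\]
None of these constants depends on $k$. Let $C_1$ be given by Proposition~\ref{prop:convex} for this value of $\alpha$.

\emph{Step 1: choice of $R$ and $k$.} Choose an integer $J$ such that $4^{d+2}\bt C_1/(cJ)\leq\varepsilon\chi/2$. Starting from $R_1:=1$, choose inductively integers $k_j\geq k_0(\alpha,R_j)$ and set $R_{j+1}:=3k_j^2$, for $1\leq j\leq J$. We take each $k_j\geq R_j$ large enough for the preceding lemmas to apply, and such that
\[
\epsilon_{k_j}\leq\varepsilon,\qquad2\bt\Lambda^*C_1\big(e^{-k_j}+\epsilon_{k_j}\big)/c\leq\varepsilon\chi/4.
\]
Let $t$ be large enough for all these finitely many scales, and let $B\subset\Z^d$. The intervals $(R_j,R_{j+1}]$ are disjoint, so there exists $j\leq J$, depending on $t$ and $B$, such that
\begin{equation}\label{eq:plateau}
\frac1t\int_{-\bt}^{\bt}\int_0^{t+\tau}\PP\big(R_j<\diam\cC^{t+\tau}_u\leq R_{j+1}\big)\,du\,d\tau\leq\frac{4\bt}{J}.
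\end{equation}
We use the window with $k=k_j$, and we take $R=R_j$.

\emph{Step 2: the error term is small.} Let $\Gamma(\tau)$ be the sum over admissible cubes of the quantities $W(k+\tau)$ of Proposition~\ref{prop:convex}. Note that $\Gamma\leq\Lambda$. The total error in that proposition is
\[
\cE(\tau):=\alpha\Lambda(\tau)+C_1\Gamma(\tau).
\]
For fixed $\sigma$, the time $s+\sigma$ is uniform on a subinterval of $[0,t+\tau]$ of length at least $t/2$. Hence Lemma~\ref{lem:bounded}, Lemma~\ref{lem:wide} and \eqref{eq:plateau} give
\begin{equation}\label{eq:VGamma}
\int_{-\bt}^{\bt}\EE[\one_\cV\,V(\tau)\Gamma(\tau)]\,d\tau\leq\frac{8\cdot4^d\,\bt}{J}+2\bt\Lambda^*e^{-k}.
\end{equation}

On $\cV$, let $\mathcal I$ be the largest subinterval of $[-\bt,\bt]$ which contains $0$ and on which $\widetilde V\geq c$. For $\tau\in\mathcal I$, we have
\[
c\,\Gamma\leq\widetilde V\,\Gamma\leq V\Gamma+\Lambda^*(\widetilde V-V).
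\]
By \eqref{eq:VGamma}, Lemma~\ref{lem:loss} and the choices made in Step~1,
\[
\EE\Big[\one_\cV\int_{\mathcal I}\cE\Big]\leq2\bt\alpha\Lambda^*+\frac{C_1}{c}\Big(\frac{8\cdot4^d\,\bt}{J}+2\bt\Lambda^*(e^{-k}+\epsilon_k)\Big)\leq\varepsilon\chi.
\]
Consequently, the event $\cV':=\cV\cap\{\int_{\mathcal I}\cE\leq\chi\}$ satisfies $\PP(\cV\setminus\cV')\leq\varepsilon$.

\emph{Step 3: on $\cV'$, we have $\mathcal I=[-\bt,\bt]$.} Each admissible cube satisfies $q_Q(0)\leq1-V(0)\leq1-\varepsilon$. For $\tau\in\mathcal I$, the second inequality of Proposition~\ref{prop:convex} and the Cauchy--Schwarz inequality give
\[
|q_Q(\tau)-q_Q(0)|\leq(\bt\chi)^{1/2}\leq\varepsilon/2.
\]
Since $-\log(1-q)\leq q/(1-q)$, it follows that $\widetilde V(\tau)\geq e^{-2\Lambda^*/\varepsilon}=2c$ on $\mathcal I$. The claim follows from the continuity of $\widetilde V$.

\emph{Step 4: convexity.} We keep working on $\cV'$. Let $\Lambda^+$ be the sum of the functions $q_Q$ over the admissible cubes such that $q_Q(\tau_0)>q_Q(0)$. Let $\iota$ be the sign of $\tau_0$, and set
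\[
\Phi(x):=e^{-\beta x}\Lambda^+(\iota x),\qquad x\in[0,\bt].
\]
The first inequality of Proposition~\ref{prop:convex}, applied with $\iota\beta$, gives $\Phi''(x)\geq-\cE(\iota x)$. Comparing $\Phi$ with its chord, we get
\[
\Phi(|\tau_0|)\leq\Phi(0)+\frac{|\tau_0|}{\bt}\,\Phi(\bt)+|\tau_0|\chi.
\]
By Lemma~\ref{lem:bounded}, $\Phi(0)\leq L$ and $\Phi(\bt)\leq2^{d+2}L$. Using \eqref{eq:choice}, we obtain
\[
\widetilde V(0)-\widetilde V(\tau_0)\leq\Lambda^+(\tau_0)-\Lambda^+(0)
\leq(e^{\beta|\tau_0|}-1)L+2\Big(\frac{2^{d+2}L|\tau_0|}{\bt}+\bt\chi\Big)\leq3\varepsilon.
\]

\emph{Step 5: conclusion.} The difference $V(0)-V(\tau_0)$ is at most $\varepsilon$ outside $\cV$, and at most $1$ on $\cV\setminus\cV'$. On $\cV'$, it is at most $3\varepsilon+\widetilde V(\tau_0)-V(\tau_0)$. By \eqref{eq:UV} and Lemma~\ref{lem:loss},
\[
U_{t+\tau_0}(A,B)-U_t(A,B)\leq\varepsilon+\varepsilon+3\varepsilon+\epsilon_k\leq6\varepsilon.
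\]
This holds for all large $t$ and all $B$, and $\varepsilon$ was arbitrary.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\section{Entire solutions and fronts}\label{sec:front}

We return to the forward process $\eta$ and derive the remaining results.

\begin{proof}(Corollary~\ref{cor:entire})
Let $F$ be local and let $\tau>0$. If the law of $\eta^{B_n}_{t_n}$ converges to $\mu$, then the Feller property and Theorem~\ref{thm:main} give
\[
\mu P_\tau F=\lim_nP_{t_n+\tau}F(B_n)=\lim_nP_{t_n}F(B_n)=\mu F.
\]
This proves (i). If $(\mu_t)$ is an entire solution, then for all $u>0$,
\[
|\mu_{t+\tau}F-\mu_tF|=|\mu_{t-u}(P_{u+\tau}F-P_uF)|\leq\|P_{u+\tau}F-P_uF\|_\infty.
\]
Letting $u\to\infty$ gives (ii).
\end{proof}

For Theorem~\ref{thm:front}, we need the known description of the invariant measures.

\begin{lem}\label{lem:invariant}
For each process in Theorem~\ref{thm:front}, there is a translation-invariant law $\bar\nu$ such that every invariant measure is a mixture of $\bar\nu$ and $\delta_\emptyset$. Moreover, $\bar\nu(\eta\cap A=\emptyset)\to0$ as $|A|\to\infty$.
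\end{lem}

\begin{proof}
It suffices to show that, from every initial state, the law of $\eta_t$ converges to such a mixture. For the supercritical contact process, this is the complete convergence theorem of Bezuidenhout and Grimmett \cite{BezG}, with $\bar\nu$ the upper invariant measure. Both statements can be found in \cite[Part~I, Section~2]{Liggett}.

The biased voter model started from a finite set $A$ dies out with probability $(v/(b+v))^{|A|}$, by the gambler's ruin formula. Bramson and Griffeath \cite{BraG} proved that, almost surely on survival, it eventually contains every given finite set at all later times. By monotonicity, an infinite initial state leads to complete occupation. We can thus take $\bar\nu=\delta_{\Z^d}$.

The dual of $A+A\leftrightarrow A$ is the biased voter model with $v=a$. By \eqref{eq:duality} and the previous paragraph, for every nonempty $B$ and every finite $A$,
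\[
\PP(\eta_t^B\cap A=\emptyset)\to\big(a/(a+b)\big)^{|A|}.
\]
So $\bar\nu$ is the product measure of density $b/(a+b)$.
\end{proof}

\begin{proof}(Theorem~\ref{thm:front})
By Corollary~\ref{cor:entire}(i), Lemma~\ref{lem:invariant} and the compactness of the space of laws, every local function $F$ satisfies
\begin{equation}\label{eq:mixture}
\limsup_{t\to\infty}\ \sup_B\ \big|\EE F(\eta^B_t)\big|\leq\max\big(|F(\emptyset)|,|\bar\nu F|\big).
\end{equation}
Since the supremum is over all $B$, the same bound holds uniformly over the translates of $F$.

Taking $F=\one\{x\in\eta\}-\one\{y\in\eta\}$ with $|x-y|=1$ gives the first statement. Next, let $F$ be the indicator that $0$ is occupied and that $e_1,2e_1,\dots,me_1$ are empty. The event $\{h^B_t=n\}$ implies that the translate of $F$ by $ne_1$ equals $1$. Hence
\[
\limsup_{t\to\infty}\ \sup_{B,n}\ \PP(h_t^B=n)\leq\bar\nu\big(\eta\cap\{e_1,\dots,me_1\}=\emptyset\big),
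\]
and the right-hand side tends to $0$ as $m\to\infty$.
\end{proof}

\begin{rem}
In \cite{Moro}, the height of the interface of $A+A\leftrightarrow A$ is the largest $n$ such that the empirical density in a box of fixed size around $ne_1$ exceeds half of the equilibrium density. The same proof applies to this definition. In \eqref{eq:mixture}, take for $F$ the indicator that this condition holds at $0$ and fails at $e_1,\dots,me_1$. Then $F(\emptyset)=0$, and $\bar\nu F\to0$ as $m\to\infty$ because $\bar\nu$ is a product measure.
\end{rem}

\appendix

\section{Existence of the rate function}\label{app:rate}

\begin{proof}(Lemma~\ref{lem:rate})
Let $g(t,x):=-\log G(t,x)\geq0$. Concatenating open paths gives
\[
g(t+s,x+y)\leq g(t,x)+g(s,y).
\]
Let $b_*:=\min_ib(\pm e_i)$, and let $j$ be the $\ell^1$ norm of $x$. Require the marks met by a particle during $[0,t]$ to be exactly the $j$ branching marks along a fixed shortest lattice path from $0$ to $x$. This shows that $G(t,x)\geq e^{-rt}(b_*t)^j/j!$. Hence, for every $K$ there exists $C'_K$ such that $g(t,x)\leq C'_Kt$ whenever $|x|\leq Kt$.

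Define $I(w)$ as the lower limit of $g(t,x)/t$ as $t\to\infty$ and $x/t\to w$. It is finite, and we claim that it is a limit. Let $\epsilon\in(0,1/2)$, and choose $(s,y)$ such that $|y/s-w|\leq\epsilon$ and $g(s,y)\leq s(I(w)+\epsilon)$. Let $t$ be large, let $|x/t-w|\leq\epsilon$, and set $n:=\lfloor(1-\epsilon)t/s\rfloor$. Then
\[
t-ns\in[\epsilon t,2\epsilon t]\qquad\text{and}\qquad|x-ny|\leq(|w|+2)(t-ns).
\]
Therefore,
\[
g(t,x)\leq ng(s,y)+g(t-ns,x-ny)\leq t\big(I(w)+\epsilon+2\epsilon C'_{|w|+2}\big),
\]
which proves the claim.

Subadditivity now implies that $I$ is convex, hence continuous, and that $tI(x/t)\leq g(t,x)$. The convergence holds along every sequence with $x/t\to w$, so it is uniform on compact sets. Finally, \eqref{eq:far} shows that $I(w)\to\infty$ as $|w|\to\infty$, and so the sublevel sets of $I$ are compact.
\end{proof}

\end{document}
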